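\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Link}{\operatorname{Link}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Link Maps Determine the Rational Pontryagin Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the spaces $\Link(P,Q;N)$ of link maps, taken as a functor of
$P$ and $Q$ up to weak equivalence, determine the rational Pontryagin classes
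of a closed orientable manifold $N$. They therefore determine a simply
connected $N$ of dimension at least five up to finitely many possibilities. In
odd dimensions it is enough to know which classical linking numbers occur.
This strengthens Novikov's topological invariance theorem. It also shows that
no description of link maps in terms of the homotopy type of $N$, such as the
one that holds in the stable range, can hold in all dimensions, even for simply
connected $N$ and even on path components.
\end{abstract}

\maketitle
\tableofcontents
\parskip=4pt
\parindent=0cm

\section{Introduction}\label{S:intro}

Let $N$ be a closed manifold of dimension $n$. For compact polyhedra $P$ and
$Q$, write $\Link(P,Q;N)$ for the space of \emph{link maps}, pairs of maps
$f:P\to N$ and $g:Q\to N$ whose images do not meet. It is a contravariant
functor of $(P,Q)$. We ask how much of $N$ this functor remembers.

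In a stable range the answer is homotopy-theoretic. Goodwillie and Munson
\cite{GM} showed that a generalized linking number gives a
$(2(n-\dim P-\dim Q)-3)$-connected map from the homotopy fiber of
$\Link(P,Q;N)\to\Map(P\amalg Q,N)$ to the infinite loop space of a Thom
spectrum; see also Hatcher and Quinn \cite{HQ} and Klein and Williams
\cite{KW}. That spectrum involves the tangent bundle of $N$ only as a stable
spherical fibration, so it is unchanged when $N$ is replaced by a homotopy
equivalent closed manifold. One might hope that more elaborate homotopy theory
would describe link maps without any restriction on dimensions. We prove that
the functor knows much more than the homotopy type.

Note first that a natural bijection
$\pi_0\Link(-,-;N)\cong\pi_0\Link(-,-;N')$ gives, on setting $Q=\emptyset$, a
natural bijection $[P,N]\cong[P,N']$. By the Yoneda lemma this is composition
with a homotopy equivalence $h:N\to N'$, which we call the \emph{induced} one.

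\begin{thm}\label{T:main}
Let $N$ and $N'$ be closed connected orientable manifolds. Suppose that the
functors $\Link(-,-;N)$ and $\Link(-,-;N')$ are connected by a zigzag of
natural weak equivalences. Then the induced homotopy equivalence satisfies
$h^*p_i(N')=p_i(N)$ in $H^{4i}(N;\Q)$ for all $i$.
\end{thm}

In dimensions at least five, only finitely many closed simply connected
manifolds have a given homotopy type and given rational Pontryagin classes
\cite[\S13]{Su}. Hence:

\begin{cor}
If $N$ is closed and simply connected and $n\geq5$, then up to diffeomorphism
only finitely many closed manifolds have a link map functor weakly equivalent
to that of $N$.
\end{cor}

Finite ambiguity cannot be avoided here, since homeomorphic manifolds have
isomorphic functors. For the same reason Theorem \ref{T:main} contains
Novikov's theorem \cite{No2} that homeomorphisms of such manifolds preserve
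rational Pontryagin classes.

When $n$ is odd much less information is needed. Say that a homotopy
equivalence $h:N\to N'$ of degree one \emph{transports} a link map $(f,g)$ if
$(hf,hg)$ is homotopic to a link map with the same linking numbers as $(f,g)$.
These are the classical integer linking numbers, recalled in Section
\ref{S:conv}.

\begin{thm}\label{T:odd}
Let $h:N\to N'$ be a homotopy equivalence of degree one between closed
connected oriented manifolds of odd dimension. Suppose that either
\begin{enumerate}
\item[(a)] $h$ and its homotopy inverse transport all link maps, or
\item[(b)] $h$ is induced by a natural bijection
$\pi_0\Link(-,-;N)\cong\pi_0\Link(-,-;N')$.
\end{enumerate}
Then $h$ preserves the rational Pontryagin classes.
\end{thm}

In (a) the link maps are transported one at a time, with no compatibility and
no metric control. Sometimes a single explicit link suffices. Let
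$\Sigma\subset S^3$ be the standard Heegaard surface of genus three, and let
$\Theta_a,\Theta_b$ be wedges of three circles that are spines of the two
handlebodies.

\begin{thm}\label{T:example}
If a homotopy equivalence $S^4\times S^3\to N'$ of closed manifolds transports
the inclusion of $P=S^4\times\Sigma$ and
$Q=S^4\times(\Theta_a\amalg\Theta_b)$, then $p_1(N')=0$.
\end{thm}

Since $\pi_6(S^3)$ is finite, infinitely many linear $S^3$-bundles over $S^4$
are fiber homotopically trivial and have $p_1\neq0$. This link cannot be
transported to any of their total spaces.

Remark: For finite sets $P$ and $Q$ the spaces $\Link(P,Q;N)$ are partial
configuration spaces. Longoni and Salvatore \cite{LS} showed that these can
distinguish homotopy equivalent lens spaces. For simply connected $N$ the
results on configuration spaces go the other way: see \cite{CW,Id1} for real
homotopy invariance and \cite{Id2} for integral results. Among strengthenings
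of Novikov's theorem, the closest to ours is Ferry's \cite{Fe}, that in high
dimensions a map of closed manifolds with sufficiently small point inverses is
homotopic to a homeomorphism. His hypothesis keeps every pair of distant
points apart by one and the same map. Ours keeps two subsets apart at a time
and lets each cross itself freely.

The proof starts as Novikov's does, by placing a hypersurface with a large
fundamental group near a framed submanifold. Following Gromov \cite{Gr} we use
a product of surfaces in place of Novikov's torus. Gromov's flat bundles are
not available to us, since a link map retains essentially only nilpotent
information about its complement, as Milnor \cite{Mi} found for classical
links. We use instead the skew field of a nilpotent group, a kind of
coefficient system familiar from the work of Cochran, Orr and Teichner
\cite{COT}. The ring theory behind the argument is due to McConnell and Pettit
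\cite{MP} and to Brookes and Groves \cite{BG,Br}.

We do not know whether Theorem \ref{T:odd} holds in even dimensions, or
whether the link map functor determines the homeomorphism type.

\subsection{Conventions}\label{S:conv}

Manifolds are smooth, and compact ones are regarded as polyhedra. Maps to $N$
are continuous; when $P$ and $Q$ are manifolds, smooth link maps give the same
weak homotopy type. Naturality refers to PL maps of $P$ and $Q$. Homotopic
maps have the same effect on $\pi_0\Link$, so on $\pi_0$ naturality extends to
all maps. Homology has integer coefficients unless others are shown. We write
$\cL(M)$ for the Hirzebruch class. To preserve it is the same as to preserve
the rational Pontryagin classes.

Let $(f,g)$ be a link map in a closed connected oriented $n$-manifold $M$. If
$z\in H_i(P)$ and $w\in H_{n-1-i}(Q)$ both vanish in $H_*(M)$, the
\emph{linking number} $\lk(z,w)$ is the intersection number of $g_*w$ with a
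chain bounded by $f_*z$. It is invariant under link homotopy and extends to
rational classes.

An \emph{exterior} of $g$ is the closure $U$ of $M-V$, where $V$ is a disjoint
union of compact connected manifold neighborhoods of the components of $g(Q)$.
Every compact subset of $M-g(Q)$ lies in an exterior. Duality gives an exact
sequence
\begin{equation}\label{E:alex}
H^i(M)\to H^i(U)\xrightarrow{\ \delta\ }H_{n-1-i}(V)\to H_{n-1-i}(M).
\end{equation}
If $f(P)\subset U$ and $\delta c=g_*w$, then for every $z$ that vanishes in
$H_i(M)$,
\begin{equation}\label{E:lk}
\langle f^*c,z\rangle=\pm\lk(z,w),
\end{equation}
with a sign depending only on $i$ and $n$.

\section{Outline of the proof of Theorem \ref{T:odd}}\label{S:outline}

In this section we reduce Theorems \ref{T:odd} and \ref{T:example} to three
propositions, which are proved in Sections \ref{S:cup} and \ref{S:skew}.
Theorem \ref{T:main} is deduced in Section \ref{S:circle}.

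Let $n=2l+1$. Fix a closed connected oriented submanifold $X^{4i}\subset N$
with a tubular neighborhood $X\times\R^{2m+1}$, where $m\geq1$. We first build
a link inside this neighborhood.

A \emph{marking} of a space $Y$ is a family of classes
$a_{js},b_{js}\in H^1(Y)$, for $1\leq j\leq m$ and $1\leq s\leq3$, such that
in $H^2(Y;\Q)$
\begin{equation}\label{E:mark}
a_{js}b_{jt}=0\quad(s\neq t),\qquad a_{j1}b_{j1}=a_{j2}b_{j2}=a_{j3}b_{j3}.
\end{equation}
We then put $\omega=\prod_ja_{j1}b_{j1}\in H^{2m}(Y)$. For example,
$S^3-(\Theta_a\cup\Theta_b)\simeq\Sigma$ has a marking with $m=1$. Its classes
$a_s\in H^1(S^3-\Theta_a)$ and $b_s\in H^1(S^3-\Theta_b)$ are dual to the
circles of the spines and restrict to a symplectic basis of $H^1(\Sigma)$. We
take $\Sigma$, $\Theta_a$ and $\Theta_b$ to lie in $\R^3$, with $\Theta_a$ on
the bounded side of $\Sigma$.

Put $X_0=X$. Suppose that $1\leq j\leq m$ and that
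$X_{j-1}\cong X\times\Sigma^{j-1}$ has been constructed, with a tubular
neighborhood $X_{j-1}\times\R^d$, $d=2(m-j)+3$. Embed $S\times\R^3$ as an open
subset of $\R^d$, where $S=S^{d-3}$ if $j<m$ and $S$ is a point if $j=m$. Set
\[
A_j=X_{j-1}\times S\times\Theta_a,\qquad
B_j=X_{j-1}\times S\times\Theta_b,\qquad
X_j=X_{j-1}\times\{\mathrm{pt}\}\times\Sigma .
\]
Inside $X_{j-1}\times S\times\R^3$ there is a tubular neighborhood
$X_j\times\R^{d-2}$ that misses $A_j\cup B_j$, so the construction continues.

Let $Q$ be the union of the disjoint connected $(n-2)$-dimensional polyhedra
$A_j$ and $B_j$, and let $g_0:Q\to N$ be the inclusion. Let $U_0$ be the
exterior given by a thin regular neighborhood of $Q$. Let $W_0$ be the
component of $\partial U_0$ surrounding $A_m$. It is parallel in $U_0$ to
$X_m=X\times\Sigma^m$.

The Pontryagin--Thom map $N\to S^3$ of $X_{j-1}\times S\times\R^3$ pulls $a_s$
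and $b_s$ back to classes $a_{js}\in H^1(N-A_j)$ and $b_{js}\in H^1(N-B_j)$.
These mark $U_0$. On $X\times\Sigma^m$ they come from the $j$th factor
$\Sigma$. We can therefore orient $W_0$ so that
\begin{equation}\label{E:cap}
\omega\cap[W_0]\ \text{ maps to }\ [X]\in H_{4i}(N).
\end{equation}

We will carry $Q$ back and forth between $N$ and $N'$, each time taking along
the whole of its current exterior. A \emph{chain of length $T$} consists of
\begin{itemize}
\item closed oriented manifolds $N=M_0,M_1,\dots,M_T$ and homotopy
equivalences $h_r:M_r\to M_{r+1}$ of degree one,
\item maps $g_r:Q\to M_r$ with exteriors $U_r$, starting with $g_0$ and $U_0$,
\item maps $e_r:U_r\to U_{r+1}$ that are homotopic in $M_{r+1}$ to $h_r|U_r$.
\end{itemize}
Write $f_r:U_0\to U_r$ and $k_r:N\to M_r$ for the composites of the $e$'s and
of the $h$'s. We require:
\begin{enumerate}
\item[(C1)] For each link map $(f_r,g_r)$, we have $\lk([W_0],q-q')=0$ for all
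$q,q'\in Q-A_m$.
\item[(C2)] The map $g_T$ is homotopic to $k_Tg_0$, and $(f_T,g_T)$ has the
same linking numbers as $(f_0,g_0)$.
\end{enumerate}
Put $\lambda_r=\langle\cL(M_r),k_{r*}[X]\rangle$.

\begin{thm}\label{T:chain}
Suppose that $U_0$ is homotopy equivalent to a CW complex with fewer than $T$
cells of dimension $l$. Then every chain of length $T$ has
$\lambda_r=\lambda_{r+1}$ for some $r<T$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{T:example}]
Take $X=S^4$ and $m=1$. Then $U_0$ deformation retracts to $S^4\times\Sigma$,
which has no $3$-cells. A transported link map gives a chain of length one, so
$\lambda_1=\lambda_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:odd}]
We show that $\langle\cL(N),x\rangle=\langle\cL(N'),h_*x\rangle$ for
$x\in H_{4i}(N)$, $i\geq1$. If $4i=n-1$ this holds for every homotopy
equivalence \cite{No1}. Otherwise $n-4i=2m+1$ with $m\geq1$. A nonzero
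multiple of any cohomology class of odd degree on a finite complex is pulled
back from a sphere \cite{Se}. So a nonzero multiple of $x$ is represented by a
framed submanifold $X$, which we make connected by adding tubes. It is now
enough to construct chains of every even length $T$ in which $h_r$ is
alternately $h$ and its homotopy inverse.

In case (a), transport the link map consisting of $U_r\subset M_r$ and $g_r$.
Call the result $(e_r,g_{r+1})$, and choose an exterior $U_{r+1}$ containing
$e_r(U_r)$. By induction every $(f_r,g_r)$ has the linking numbers of
$(f_0,g_0)$, and $g_r\simeq k_rg_0$. This gives (C1) and (C2).

In case (b), let $\theta$ be the natural bijection. Obtain $(e_r,g_{r+1})$ by
applying $\theta$ or $\theta^{-1}$ to the same link map, and choose $U_{r+1}$
as before. By naturality $e_r\simeq h_r|U_r$, and the class $[f_r,g_r]$ is
$[f_0,g_0]$ for even $r$ and $\theta[f_0,g_0]$ for odd $r$. This gives (C2).
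Two points $q,q'\in Q-A_m$ are joined by a path in $N-W_0$. Hence the
restriction of $[f_0,g_0]$ to $(W_0,\{q,q'\})$ is pulled back from
$(W_0,\mathrm{pt})$. By naturality the same is true of $\theta[f_0,g_0]$,
which gives (C1).
\end{proof}

Here are the three ingredients of Theorem \ref{T:chain}. The first two concern
an arbitrary chain.

\begin{prop}\label{P:wall}
For each $r$, the class $f_{r*}[W_0]\in H_{n-1}(U_r)$ is the fundamental class
of a union $W_r$ of components of $\partial U_r$, oriented as part of the
boundary of $U_r$ or as part of the boundary of $-U_r$.
\end{prop}

\begin{prop}\label{P:extend}
There is a marking of $U_T$ that $f_T$ pulls back to the marking of $U_0$.
\end{prop}

The third uses a nilpotent group. Let $\Gamma=(\Z^3\oplus\Z^3)^m$, with
elements $\gamma=(\alpha_j,\beta_j)_j$ written as column vectors. Let
$C=(M_3(\Q)/\Q I)^m$, where $I$ is the identity matrix. Let $G$ be the central
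extension of $\Gamma$ by $C$ with cocycle
$(\gamma,\gamma')\mapsto(\alpha_j\beta_j'^{\,t})_j$. The commutator of lifts
of $\gamma$ and $\gamma'$ is
\begin{equation}\label{E:comm}
(\alpha_j\beta_j'^{\,t}-\alpha'_j\beta_j^{\,t})_j\in C.
\end{equation}
Classes $a_{js},b_{js}$ on a compact polyhedron define a principal
$\Gamma$-bundle. The obstruction to lifting it to a $G$-bundle consists, up to
sign, of the matrices $(a_{js}b_{jt})_{s,t}$ modulo scalar matrices. So the
bundle lifts exactly when the classes form a marking.

The ring $\Q G$ has a skew field of fractions $D$, with involution induced by
$g\mapsto g^{-1}$. A $G$-bundle defines cohomology with coefficients in $D$.

\begin{prop}\label{P:vanish}
Let $W$ be a closed oriented manifold of dimension $2l=4i+2m$ with a principal
$G$-bundle. If the $(-1)^l$-Hermitian cup product form on $H^l(W;D)$ is zero
in the Witt group of $D$, then $\langle\cL(W)\,\omega,[W]\rangle=0$.
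\end{prop}

The analogous statement for a free abelian group is false: a torus is acyclic
over the field of rational functions and has a nonzero higher signature. This
is why tori are of no use to us. The genus has to be at least three so that no
matrix in \eqref{E:comm} is a nonzero scalar.

\begin{proof}[Proof of Theorem \ref{T:chain}]
Lift the marking of Proposition \ref{P:extend} to a $G$-bundle on $U_T$, and
pull it back to every $U_r$. On $H^l(U_r;D)$ consider the possibly degenerate
form
\[
\psi_r(x,y)=\langle x\cup y,[W_r]\rangle .
\]
Let $\bar\psi_r$ be its quotient by its radical. Since
$e_{r*}[W_r]=[W_{r+1}]$, the map $e_r^*$ preserves these forms. Restricting it
to a complement of the radical gives an isometric embedding of
$\bar\psi_{r+1}$ in $\bar\psi_r$. The hypothesis on cells gives
$\rank\bar\psi_0<T$. The rank cannot drop $T$ times, so
$\bar\psi_r\cong\bar\psi_{r+1}$ for some $r<T$.

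Next, every $\bar\psi_r$ is Witt equivalent to the form on $H^l(W_r;D)$. Let
$J\subset H^l(W_r;D)$ be the image of $H^l(U_r;D)$. By Poincar\'e--Lefschetz
duality, the image of $H^l(U_r;D)$ in
\[
H^l(\partial U_r;D)=H^l(W_r;D)\oplus H^l(\partial U_r-W_r;D)
\]
is its own orthogonal complement. If $x\in J^\perp$, then $(x,0)$ is
orthogonal to this image and so belongs to it. Thus $J^\perp\subset J$, and
$\bar\psi_r=J/J^\perp$ has the Witt class of $H^l(W_r;D)$.

For the $r$ found above, Proposition \ref{P:vanish} therefore applies to
$W_r\amalg-W_{r+1}$. Finally $\cL(W_r)$ is the restriction of $\cL(M_r)$, and
$\omega\cap[W_r]=f_{r*}(\omega\cap[W_0])$. By \eqref{E:cap} we get
$\langle\cL(W_r)\,\omega,[W_r]\rangle=\lambda_r$, and likewise for $r+1$.
\end{proof}

\section{Linking numbers and cup products}\label{S:cup}

\begin{proof}[Proof of Proposition \ref{P:wall}]
Put $z_r=f_{r*}[W_0]$, and let $V_r$ be the closure of $M_r-U_r$. The class
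$z_r$ vanishes in $M_r$. By the exact sequence of $(M_r,U_r)$,
\[
z_r=\sum_Y w_Y[\partial Y],\qquad w_Y\in\Z,
\]
where $Y$ runs over the components of $V_r$. We may add the same constant to
all the $w_Y$. If $g_r(q)\in Y$ and $g_r(q')\in Y'$, then
$\lk([W_0],q-q')=\pm(w_Y-w_{Y'})$. By (C1) we may therefore assume that
$w_Y=0$ whenever $Y$ meets $g_r(Q-A_m)$. Every component of $V_r$ meets
$g_r(Q)$, and $A_m$ is connected. Hence $z_r=w[\partial Y]$ for some integer
$w$, where $Y$ is the component containing $g_r(A_m)$.

It follows that $z_T$ is $w$ times a class in $H_{n-1}(U_T)$ that vanishes in
$M_T$. By (C2), $z_T$ has linking number $\pm1$ with $q-q'$ when $q\in A_m$
and $q'\in B_m$. So $w=\pm1$.
\end{proof}

For the second proposition the difficulty is that self-intersections of
$g_T$ create new homology, in which the relations \eqref{E:mark} might fail.
We show that any failure comes from the homology of $Q$ itself, where linking
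numbers detect it.

\begin{proof}[Proof of Proposition \ref{P:extend}]
Write $M,U,V,f,g$ for $M_T,U_T,V_T,f_T,g_T$. We identify the homology of the
regular neighborhood of $Q$ in $N$ with $H_*(Q)$. Since $U_0$ contains the
complement of a tubular neighborhood of $X$, and $X$ has codimension at least
three,
\begin{equation}\label{E:onto}
H_p(U_0)\to H_p(N)\cong H_p(M)\ \text{ is onto for }p\leq2.
\end{equation}

Distinct components of $Q$ have disjoint images under $g$. Indeed, suppose
that $q$ and $q'$ lie in different components. The component of
$\partial U_0$ surrounding the first has linking number $\pm1$ with $q-q'$, so
$g(q)\neq g(q')$ by (C2).

Fix $j$ and omit it from the notation. Let $V_A$ and $V_B$ be the two distinct
components of $V$ containing $g(A)$ and $g(B)$. Since $a_s$ extends over
$N-A$, the class $\xi_s=\delta a_s$ lies in $H_{n-2}(A)$. It vanishes in $N$,
so $g_*\xi_s$ vanishes in $M$. By \eqref{E:alex} there is a class
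$a'_s\in H^1(M-\operatorname{int}V_A)$ with $\delta a'_s=g_*\xi_s$. By
\eqref{E:lk} and (C2), the classes $f^*a'_s$ and $a_s$ agree on the kernel of
$H_1(U_0)\to H_1(N)$. By \eqref{E:onto} we can add to $a'_s$ a class from
$H^1(M)$ so that $f^*a'_s=a_s$. In the same way we obtain
$b'_t\in H^1(M-\operatorname{int}V_B)$ with $f^*b'_t=b_t$ and
$\delta b'_t=g_*\eta_t$, where $\eta_t\in H_{n-2}(B)$.

From now on coefficients are rational. Let $c\in H^2(U)$ be one of the classes
$a'_sb'_t$ with $s\neq t$, or one of the classes $a'_sb'_s-a'_1b'_1$. We know
that $f^*c=0$ and must show that $c=0$.

For a component $Y$ of $V$, the corresponding component of $\delta$ is
restriction to $\partial Y$ followed by the coboundary of $(Y,\partial Y)$,
and this coboundary is $H^*(Y)$-linear up to sign. The class $b'_t$ extends
over $V_A$, the class $a'_s$ extends over $V_B$, and both extend over the
other components. Hence
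\[
\delta(a'_sb'_t)=\pm\,b'_t\cap g_*\xi_s\pm a'_s\cap g_*\eta_t
=g_*\bigl(\pm\,g^*b'_t\cap\xi_s\pm g^*a'_s\cap\eta_t\bigr).
\]
Thus $\delta c=g_*\zeta$ for some $\zeta\in H_{n-3}(Q)$.

By exactness $\zeta$ vanishes in $M$, and hence in $N$. So $\zeta=\delta c_0$
for some $c_0\in H^2(U_0)$. By \eqref{E:lk} and (C2), $c_0$ agrees with
$f^*c=0$ on the kernel of $H_2(U_0)\to H_2(N)$. Therefore $c_0$ comes from
$H^2(N)$, and $\zeta=0$. Now $\delta c=0$, so $c$ comes from $H^2(M)$. Since
$f^*c=0$, \eqref{E:onto} shows that $c=0$.
\end{proof}

\section{Skew fields and higher signatures}\label{S:skew}

We now prove Proposition \ref{P:vanish}. A higher signature is read off from a
form over a Laurent polynomial ring, and it is normally lost on passing to
fractions. We will find two-variable Laurent rings $E\subset D$ that behave
like Dedekind domains, so that nothing is lost.

Let $K$ be the field of fractions of the commutative domain $\Q C$, and let
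$\Lambda=K\otimes_{\Q C}\Q G$. Choose lifts $x^\gamma\in G$ of the elements
$\gamma\in\Gamma$, with $x^0=1$. These \emph{monomials} form a $K$-basis of
$\Lambda$. They commute up to the scalars \eqref{E:comm}, which lie in the
torsion-free subgroup $C\subset K^\times$. As an iterated skew Laurent
polynomial ring over $K$, the ring $\Lambda$ is a left and right Noetherian
domain. Its skew field of fractions is $D$.

Fix $j$. Write $\Gamma=\Gamma'\oplus\Z^2$, where $\Z^2$ records the first
coordinates of $\alpha_j$ and $\beta_j$. Let $x$ and $y$ be the monomials of
the basis vectors of $\Z^2$. Let $\Lambda'$ be the span of the monomials of
$\Gamma'$ and $F\subset D$ its skew field of fractions. Put
\[
E=E_j=\bigoplus_{(p,p')\in\Z^2}Fx^py^{p'}\subset D.
\]
This is a skew Laurent extension of the principal ideal domain
$F[x^{\pm1}]$. It is a $\Z^2$-graded Noetherian domain, it contains $\Lambda$,
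and it is preserved by the involution.

The next lemma is an instance of the theory of \cite{BG,Br}, which relates
small modules over $\Lambda$ to commuting monomials. We include a direct
proof. Its second step is a variant of an argument of Bieri and Strebel
\cite{BS}.

\begin{lem}\label{L:nomodules}
No nonzero $E$-module is finite-dimensional over $F$.
\end{lem}

\begin{proof}
Suppose that $M$ is such a left module. Choose $0\neq e\in M$, and let
$J\subset\Lambda$ be the annihilator of $e$. Choose an injective homomorphism
$\chi:\Gamma'\to\R$. For $\mu\in\R^2$ define a weight on $\Gamma$ by
\[
w_\mu(\gamma',\nu)=\chi(\gamma')+\langle\mu,\nu\rangle .
\]
For $0\neq p\in\Lambda$, let $\ini_\mu p$ be the sum of its terms of least
weight.

\emph{Step 1. For every $\mu$ there is $p\in J$ with $\ini_\mu p=1$.}
The $K$-span $J_\mu$ of the elements $\ini_\mu p$, $p\in J$, is a left ideal.
If $1\in J_\mu$, then $1$ is a sum of such elements of weight zero, and the
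sum of the corresponding $p$ is as required. So suppose that $\bar1\neq0$ in
$\Lambda/J_\mu$.

The elements $e,xe,x^2e,\dots$ are linearly dependent over $F$. Clearing
denominators gives a nonzero $p\in J$ supported in $\Gamma'\oplus\Z(1,0)$. The
support of $\ini_\mu p$ lies in a coset of the kernel of $w_\mu$ on this
subgroup. That kernel meets $\Gamma'$ trivially, and it is nonzero because
$\ini_\mu p$ is not a unit. It is therefore generated by one element $u$,
whose image in $\Z^2$ is $(d,0)$ with $d\neq0$. Multiplying $\ini_\mu p$ on
the left by a monomial, we find that a nonzero polynomial in $x^u$ over $K$
kills $\bar1$. In the same way a nonzero polynomial in $x^{u'}$ kills $\bar1$,
where $u'$ has image $(0,d')$ with $d'\neq0$.

Since $x^u$ and $x^{u'}$ commute up to a scalar $\tau\in C$, the $K$-span of
all the elements $(x^u)^s(x^{u'})^t\,\bar1$, $s,t\in\Z$, is
finite-dimensional. Taking determinants on this space shows that $\tau$ is a
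root of unity, so $\tau$ is trivial. But the $j$th matrix in \eqref{E:comm}
for $u$ and $u'$ has rank at most two, and its upper left entry is
$dd'\neq0$. It is not a multiple of the $3\times3$ identity matrix. This
contradiction proves Step 1.

\emph{Step 2.}
The least value of $\chi$ on the support defines a valuation $v$ on
$\Lambda'$. It extends to $F$ and is invariant under conjugation by monomials.
Choose an $F$-basis of $M$, and let $v$ of a vector be the least valuation of
its coordinates. Each of $x^{\pm1},y^{\pm1}$ acts semilinearly on $M$, and so
lowers $v$ by at most a constant. Thus
\[
v(x^{(\gamma',\nu)}e)=\chi(\gamma')+\phi(\nu),\qquad
\phi(\nu)\geq\phi(0)-\kappa|\nu|,
\]
for some function $\phi:\Z^2\to\R$ and some $\kappa>0$.

The condition $\ini_\mu p=1$ is open in $\mu$. By Step 1 and compactness there
are $\epsilon>0$ and a finite subset of $J$ with the following property. For
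each $|\mu|\leq2\kappa$, the subset contains an element
$p=1+\sum c_\gamma x^\gamma$ with $w_\mu(\gamma)\geq\epsilon$ for all $\gamma$
in the sum. Choose $\rho>0$ so small that $\rho|\nu|^2<\epsilon$ for each of
the finitely many $\gamma=(\gamma',\nu)$ that occur.

Let $\nu_0\in\Z^2$ minimize $\phi(\nu)+\rho|\nu|^2$. Comparison with $\nu=0$
gives $\rho|\nu_0|\leq\kappa$. Take $\mu=-2\rho\nu_0$ and the corresponding
$p$. For each $\gamma=(\gamma',\nu)$ in its sum,
\begin{align*}
v(x^{\nu_0}x^\gamma e)-v(x^{\nu_0}e)
&=\chi(\gamma')+\phi(\nu_0+\nu)-\phi(\nu_0)\\
&\geq\chi(\gamma')-2\rho\langle\nu_0,\nu\rangle-\rho|\nu|^2
=w_\mu(\gamma)-\rho|\nu|^2>0 .
\end{align*}
So $x^{\nu_0}pe$ has exactly one term of least valuation and cannot be zero.
This contradicts $p\in J$.
\end{proof}

The passage from this to homological dimension is of a standard kind; compare
\cite{MP}.

\begin{lem}\label{L:projective}
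Every finitely generated torsion-free $E$-module is projective.
\end{lem}

\begin{proof}
Such a module embeds in a free module, and finitely generated flat modules
over a Noetherian ring are projective. So it is enough to show that every
$E$-module $M$ has flat dimension at most one. Put $R=F[x^{\pm1}]$. Since $y$
normalizes $R$, the $R$-torsion of $M$ is an $E$-submodule. We may therefore
assume that $M$ is either torsion-free or torsion over $R$.

In the first case $M$ is flat over $R$. The usual sequence for a skew Laurent
extension,
\[
0\to E\otimes_RM'\to E\otimes_RM\to M\to0,
\]
in which $M'$ is $M$ with its $R$-action twisted by $y$, is then a flat
resolution.

In the second case, if $M\neq0$, it contains a simple $R$-submodule $S$, which
is finite-dimensional over $F$. We claim that
$E\otimes_RS=\bigoplus_py^pS$ is a simple $E$-module. A nonzero submodule $Z$
contains an element of $S\oplus\dots\oplus y^dS$, for some $d\geq0$, whose
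first and last components are nonzero. By simplicity,
$Z\cap(S\oplus\dots\oplus y^dS)$ projects onto both $S$ and $y^dS$.
Translating by powers of $y$ shows that $S\oplus\dots\oplus y^dS$ spans the
quotient by $Z$. That quotient is zero by Lemma \ref{L:nomodules}, which
proves the claim.

Thus $M$ contains a copy of $E\otimes_RS$, which has projective dimension at
most one. Applying this to successive quotients gives a continuous
well-ordered filtration of $M$ whose layers have flat dimension at most one.
The same bound then holds for $M$.
\end{proof}

\begin{lem}\label{L:witt}
The Witt group of nonsingular $(\pm1)$-Hermitian forms on finitely generated
projective $E$-modules injects into that of $D$.
\end{lem}

\begin{proof}
If a form on $M$ is Witt trivial over $D$, then $D\otimes_EM$ has a Lagrangian
$Z$, by Witt cancellation. The submodule $Z\cap M$ is its own orthogonal
complement in $M$. The quotient $M/(Z\cap M)$ is torsion-free, hence
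projective. So $Z\cap M$ is a direct summand and a Lagrangian.
\end{proof}

We need three published facts. For a $\Q$-algebra $R$ with involution, let
$L^d(R)$ denote the symmetric $L$-group \emph{tensored with $\Q$}. The
distinction between free and projective modules then plays no role.

\begin{enumerate}
\item[(L1)] \cite{Ra2} The group $L^{2d}(R)$ is the Witt group of nonsingular
$(-1)^d$-Hermitian forms, tensored with $\Q$. A closed oriented manifold $W^d$
with a principal $\pi$-bundle, together with a map $\Z\pi\to R$ of rings with
involution, has a symmetric signature $\sigma(W;R)\in L^d(R)$. It is a bordism
invariant, additive, multiplicative, and natural in $R$. If $d$ is even and
$R$ is a skew field, it is the class of the cup product form in the middle
dimension.
\item[(L2)] \cite{Ra1,MR} For a central variable $t$ with $\bar t=t^{-1}$,
inclusion and multiplication by the symmetric signature of the circle give an
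isomorphism $L^d(R)\oplus L^{d-1}(R)\cong L^d(R[t^{\pm1}])$.
\item[(L3)] \cite[\S5]{COT} The $L^2$-signature of the torsion-free nilpotent
group $G$ is a homomorphism $L^{4i}(D)\to\R$. By Atiyah's theorem \cite{At},
it sends $\sigma(Y;D)$ to the ordinary signature of $Y$, for every closed
oriented $Y^{4i}$ with a $G$-bundle.
\end{enumerate}

Suppose that $W$ as in (L1) also has a map to $S^1$ with regular fiber $W'$.
Over $B\pi\times S^1$ it is bordant to
$(W\times\mathrm{pt})\amalg\pm(W'\times S^1)$. So (L1) and (L2) give
\begin{equation}\label{E:split}
\sigma(W;R[t^{\pm1}])=0\quad\Longrightarrow\quad\sigma(W';R)=0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{P:vanish}]
Put $Y_0=W$. For $j=1,\dots,m$, let $Y_j$ be obtained from $Y_{j-1}$ by taking
a regular fiber of a map to $S^1$ representing $a_{j1}$, and within that a
regular fiber of a map representing $b_{j1}$. We show by induction that
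$\sigma(Y_j;D)=0$. For $j=0$ this is the hypothesis.

If $\sigma(Y_{j-1};D)=0$, then $\sigma(Y_{j-1};E_j)=0$ by Lemma \ref{L:witt},
since $Y_{j-1}$ has even dimension. The grading of $E_j$ defines a map of
rings with involution
\[
E_j\to D[t_1^{\pm1},t_2^{\pm1}],\qquad
c\,x^py^{p'}\mapsto c\,x^py^{p'}\,t_1^pt_2^{p'}\quad(c\in F).
\]
Hence $\sigma(Y_{j-1};D[t_1^{\pm1},t_2^{\pm1}])=0$, where $t_1$ and $t_2$
record the classes $a_{j1}$ and $b_{j1}$. Two applications of \eqref{E:split}
give $\sigma(Y_j;D)=0$.

By (L3) the signature of $Y_m$ is zero. The submanifold $Y_m\subset W$ has
trivial normal bundle and is dual to $\pm\omega$. By Hirzebruch's theorem its
signature is $\pm\langle\cL(W)\,\omega,[W]\rangle$.
\end{proof}

This completes the proofs of Theorems \ref{T:chain}, \ref{T:odd} and
\ref{T:example}.

\section{Products with a circle}\label{S:circle}

For odd $n$, Theorem \ref{T:main} follows from Theorem \ref{T:odd}(b), after
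orienting $N'$ so that $h$ has degree one. For even $n$ we use the
\emph{spaces} of link maps in $N$ to recover the link homotopy \emph{classes}
in $N\times S^1$. Write $S^1=\R/\Z$.

\begin{lem}\label{L:circle}
A zigzag of natural weak equivalences between $\Link(-,-;N)$ and
$\Link(-,-;N')$ gives a natural bijection
\[
\pi_0\Link(-,-;N\times S^1)\cong\pi_0\Link(-,-;N'\times S^1).
\]
It is compatible with the given bijection for $N=N\times0$ and
$N'=N'\times0$.
\end{lem}

\begin{proof}
Let $\cF$ be any contravariant functor from pairs $(P,Q)$ to spaces, and let
$u:P\amalg Q\to S^1$ be a PL map. For $r\geq3$ put $\epsilon=2^{-r}$, and
triangulate $S^1$ with vertices at the multiples of $\epsilon$. For a vertex
$v$ and an edge $e=[v,v+\epsilon]$, set
\[
v^+=[v-2\epsilon,v+2\epsilon],\qquad e^+=[v-\epsilon,v+2\epsilon].
\]
For a simplex $\tau$ write
$\cF_\tau=\cF(P\cap u^{-1}\tau^+,\,Q\cap u^{-1}\tau^+)$. Define a space
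$\cF_r(u)$. A point of it consists of a point of $\cF_v$ for each vertex $v$
and, for each edge $e$, a path $e\to\cF_e$ joining the restrictions of the
points at its ends. This space is a homotopy equalizer, so it respects weak
equivalences of functors. Cutting paths in half and restricting gives maps
$\cF_r(u)\to\cF_{r+1}(u)$.

Let $\cF^{S^1}(P,Q)$ be the set of pairs $(u,\xi)$ with
$\xi\in\colim_r\pi_0\cF_r(u)$, modulo the equivalence relation generated by
identifying the two ends of any such pair for
$(P\times[0,1],Q\times[0,1])$. This is a functor of $(P,Q)$. A natural weak
equivalence of functors $\cF$ induces a natural bijection on it.

Now take $\cF=\Link(-,-;N)$. A point of $\cF_r(u)$ is a map $\xi$ to $N$ from
the neighborhood $\bigcup_\tau\tau\times u^{-1}\tau^+$ of the graph of $u$ in
$S^1\times(P\amalg Q)$, such that each $\xi(t,-)$ is a link map. These
neighborhoods shrink to the graph as $r$ grows. Setting $k(y)=\xi(u(y),y)$
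gives a point of
\[
Z(u)=\{\,k:P\amalg Q\to N\mid(k,u)\text{ is a link map in }N\times S^1\}.
\]
Conversely, let $k\in Z(u)$. By compactness, the distance between $k(p)$ and
$k(q)$ is bounded away from zero for $p\in P$ and $q\in Q$ with $u(p)$
sufficiently close to $u(q)$. So $\xi_k(t,y)=k(y)$ defines a point of
$\cF_r(u)$ for large $r$, and the same holds uniformly along a path in $Z(u)$.
If $\xi$ restricts to $k$, then $\xi$ becomes uniformly close to $\xi_k$ as
$r$ grows. For large $r$, short geodesics join the two within $\cF_r(u)$.
Hence $\colim_r\pi_0\cF_r(u)=\pi_0Z(u)$.

Link maps in $N\times S^1$ can be approximated by ones whose second coordinate
is PL, and so can link homotopies between the latter, relative to their ends.
Therefore $\cF^{S^1}(P,Q)=\pi_0\Link(P,Q;N\times S^1)$, naturally in $(P,Q)$.
This gives the bijection.

When $u=0$, the map $\xi\mapsto k$ is evaluation at the vertex $0$. That
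evaluation $\cF_r(0)\to\cF(P,Q)$ is defined and natural for every $\cF$, which
gives the compatibility.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main} for even $n$]
The bijection of Lemma \ref{L:circle} induces a homotopy equivalence
$N\times S^1\to N'\times S^1$ whose restriction to $N\times0$ is homotopic to
$(h,0)$. By Theorem \ref{T:odd}(b) it preserves rational Pontryagin classes.
Restricting these classes to $N\times0$ gives $h^*p_i(N')=p_i(N)$.
\end{proof}

\end{document}
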